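\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1. #2}\par\smallskip}

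\begin{document}

\title{On Bombieri's theorem in arbitrary dimension and its exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the polarized manifolds $(X,L)$ of dimension $n\ge2$ for which $|K_X+(n+1)L|$ is not birational. In particular, the $(n+2)$-canonical map of a manifold with ample canonical divisor is birational, unless $n$ is even and $X$ is a hypersurface of degree $2n+6$ in $\bP(1^n,2,n+3)$. We also show that the optimal canonical stability of Gorenstein minimal $n$-folds is $2\lfloor n/2\rfloor+3$.
\end{abstract}

\maketitle

\section*{\rm Introduction}

Let $X$ be a projective variety of general type and $\phi_m$ its $m$-canonical map. For a minimal surface, Bombieri \cite{Bo} proved that $\phi_m$ is birational for $m\ge5$, and that $\phi_4$ is birational unless $K^2=1$ and $p_g=2$. Reider \cite{Re} derived these facts from a theorem on adjoint systems. For Gorenstein minimal 3-folds, $\phi_m$ is birational for $m\ge5$ by \cite{CCZ}. In dimension $n$, with $K_X$ Cartier and nef, quadratic bounds follow from \cite{AS} and \cite{EKL}. Han \cite{Han} recently obtained the bound $m\ge1+\lceil C_0n+3\sqrt{2\mathrm en}\rceil$, where $C_0=1.776\ldots$, and Fujita's freeness conjecture is proved in \cite{OA}. Here we find the exact bound in every dimension, and we determine the manifolds which lie on the boundary. The results are as follows.

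\begin{thm}\label{T:main}
Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension $n\ge2$. Then $|K_X+(n+1)L|$ fails to be birational if and only if $(X,L)$ is one of the following:

(a) $(\bP^n,\cO(1))$;

(b) $(\bP(\cE),\cO(1))$, where $\cE$ is a stable bundle of rank $n$ and degree $1$ on an elliptic curve;

(c) $(X_{4g+2},\cO(1))$, where $g\ge1$ and $X_{4g+2}\subset\bP(1^n,2,2g+1)$ is a smooth hypersurface of degree $4g+2$ missing the two singular points.
\end{thm}

\begin{thm}\label{T:can}
Let $X$ be a projective $n$-fold, $n\ge2$, with canonical singularities. Suppose $K_X$ is Cartier, nef and big.

(1) The map $\phi_m$ is birational for all $m\ge2\lfloor n/2\rfloor+3$. This bound is optimal for every $n$.

(2) Suppose $X$ is smooth and $K_X$ is ample. Then $\phi_{n+2}$ fails to be birational if and only if $n$ is even and $X$ is a hypersurface $X_{2n+6}\subset\bP(1^n,2,n+3)$ as in (c). In that case $K_X^n=1$ and $p_g(X)=n$.
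\end{thm}

We work over $\bC$. Following M. Chen \cite{Ch}, let $k_0(X)$ be the least $k$ with $P_k(X)\ge2$, let $k_s(X)$ be the least $k$ such that $\phi_m$ is birational for all $m\ge k$, and put $\mu_s(X)=k_s(X)/k_0(X)$. The value conjectured in \cite{Ch} for the supremum of $\mu_s$ in dimension $n$ is $2n+1$. Our extremal examples have $p_g\ge2$, so we get the following.

\begin{cor}
Among Gorenstein minimal $n$-folds of general type, the maximum of $k_s$ and the maximum of $\mu_s$ are both $2\lfloor n/2\rfloor+3$.
\end{cor}

The manifolds in (c) occur in T. Fujita's study \cite{Fu} of polarized manifolds with $L^n=1$ and $h^0(L)=n$. The difficulty in Theorem \ref{T:main} is that $L$ is not known to have any section. We first show that $L^n=1$. We then find a curve of degree $1$ through two points which are not separated, and construct the sections on its formal neighbourhood.

Section 2 is a form of the $\bQ$-divisor method of \cite{AS,He}. It uses the basis type divisors of \cite{FO} and, as in \cite{AZ}, bases compatible with two filtrations. Section 3 borrows the equality argument of \cite{KF} and the degeneration to monomial ideals of \cite{dFEM}. Counting sections on a formal neighbourhood goes back to \cite{Har}. We do not use \cite{OA}, and we have not compared its method with that of Section 2.

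\begin{remark}
Our classification needs $X$ smooth and $L$ ample. For the other varieties in Theorem \ref{T:can} with $\phi_{n+2}$ not birational, we prove only that $n$ is even and $K_X^n=1$. Without the Cartier assumption, $k_s$ can be doubly exponential in $n$ (\cite{ETW}).
\end{remark}

\section{\rm Key lemmas}

Let $X$ be a smooth projective $n$-fold. Fix a countable algebraically closed field $\Bbbk\subset\bC$ over which $X$ and the given divisors are defined. A point of $X$ is {\it generic} if it lies on no proper $\Bbbk$-subvariety. The group $\operatorname{Aut}(\bC/\Bbbk)$ is transitive on generic points. If a subvariety contains a generic point, then its very general points are generic.

We say that a divisor $M$ {\it separates $x$ from $y$} if some section of $M$ vanishes at $y$ and not at $x$. If $|M|$ is not birational, then there are generic points $x\ne y$ such that $M$ does not separate $x$ from $y$. Indeed, when $|M|\neq\emptyset$, take for $y$ another conjugate of $x$ over $\Bbbk(\Phi_M(x))$.

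Valuations are divisorial, and $A(v)$ is the log discrepancy of $v$. We say that $v$ passes through $x$ if its centre contains $x$. Given an ample divisor $H$, a $\bQ$-ideal $\prod\fa_i^{c_i}$ has {\it cost} $\sum c_ik_i$ if every $\fa_i\otimes\cO(k_iH)$ is globally generated. We use the standard properties of multiplier ideals from \cite{La}. Nadel vanishing gives the first lemma.

\begin{lemma}\label{L:nadel}
Let $\fa$ have cost $t$. Suppose $\cJ(\fa)$ is nontrivial at $x$ and at $y\neq x$, and trivial on a punctured neighbourhood of $x$. Let $D$ be a divisor such that $D-tH$ is $\bQ$-linearly equivalent to the sum of an ample $\bQ$-divisor and an effective one missing $x$. Then $K_X+D$ separates $x$ from $y$.
\end{lemma}

If $\fa$ is lc but not klt at $x$, it has a unique minimal lc centre through $x$ (\cite{Ko}, 4.41). We also need to move lc places.

\begin{lemma}\label{L:approx}
Let $\fa$ be lc at $x$. Let $v$ be an lc place whose centre contains an lc centre $Z\ni x$. Then there are lc places $v_\delta$ with centre $Z$ which decrease to $v$ on $\cO_{X,x}$ as $\delta\to0$.
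\end{lemma}
\begin{proof}
Shrink $X$, and replace $\fa$ by a general boundary with the same lc places. We may assume $v=\ord_E$, with $E$ a divisor on a dlt modification (\cite{Ko}, \S1.4). By \cite{Ko}, 4.42, each lc centre contained in the image of $E$ is the image of a stratum $W\subset E$. The dlt pair is snc at the general point of $W$. Take the monomial valuation with weight $1$ on $E$ and rational weight $\delta$ on the other boundary components through $W$.
\end{proof}

For $\gamma\in\mathbb R_{\geq0}^d$, let $|\gamma|$ be the sum of its coordinates.

\begin{lemma}\label{L:count}
(i) If $\Gamma\subset\bN^d$ is finite, then
$$\sum_{\gamma\in\Gamma}\Bigl(|\gamma|+\frac d2\Bigr)\ge\frac d{d+1}(d!)^{1/d}(\#\Gamma)^{1+1/d}.$$
(ii) Let $\emptyset\ne B\subset\bN^d$ and $\Gamma_u\subset\bN^d\times\bN^{n-d}$, $0\le u\le k$, be finite sets. Suppose $\Gamma_u+((B+\{0,1\}^d)\times0)\subset\Gamma_{u+q}$ whenever $u+q\le k$. Then
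$$\sum_{(\gamma,\beta)\in\Gamma_k}\Bigl(|\gamma|+\frac d2\Bigr)\ge d\,(d!\,\#B)^{1/d}\sum_{1\le i\le k/q}\#\Gamma_{k-iq}.$$
\end{lemma}
\begin{proof}
The left side of (i) is the integral of $|\gamma|$ over $\Gamma+[0,1]^d$. Among subsets of the orthant with given volume, this integral is least for a simplex $\{|\gamma|\le r\}$. This gives (i).

Let $N_u(\beta)$ be the size of the slice of $\Gamma_u$ over $\beta$. Thicken the sets by unit cubes and apply the Brunn--Minkowski inequality. If $N_u(\beta)>0$, we get $N_{u+q}(\beta)^{1/d}\ge N_u(\beta)^{1/d}+(\#B)^{1/d}$. Hence, in all cases,
$$N_{u+q}(\beta)^{1+1/d}\ge N_u(\beta)^{1+1/d}+(d+1)(\#B)^{1/d}N_u(\beta).$$
Sum over $\beta$ and over $u=k-iq$, and apply (i) to each slice of $\Gamma_k$.
\end{proof}

Fix coordinates $z_1,\dots,z_n$ at $x$. Order monomials by degree and then lexicographically. The least monomial $z^{\nu(s)}$ of a germ $s$ is its {\it leading monomial}.

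\begin{lemma}\label{L:initial}
Every monomial in $\cJ((z^{\nu(s_1)},\dots,z^{\nu(s_r)})^t)$ is the leading monomial of an element of $\cJ((s_1,\dots,s_r)^t)$.
\end{lemma}
\begin{proof}
Choose positive integral weights which induce the same comparisons with the given monomial, and with each $z^{\nu(s_i)}$, as our order does. Rescaling by these weights degenerates $s_i$ to $z^{\nu(s_i)}$. By the restriction theorem, the multiplier ideal on the special fibre lies in the flat limit of the multiplier ideals on the other fibres.
\end{proof}

\begin{defn}
A smooth projective curve $C$ in the smooth locus of a variety, or of a formal scheme, is {\it balanced} if its normal bundle $N$ is semistable of slope $1$. We also allow $N=0$.
\end{defn}

\begin{lemma}\label{L:h0}
Let $\widehat Y$ be a smooth formal scheme of dimension $d$ supported on a balanced curve $C$, and let $D$ be a line bundle on it. Then $h^0(\widehat Y,D)\le\binom{D\cdot C+d}{d}$ if $D\cdot C\ge0$, and $h^0(\widehat Y,D)=0$ otherwise.
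\end{lemma}
\begin{proof}
A semistable bundle of rank $r$ and slope $\mu$ has at most $r(\mu+1)$ sections if $\mu\ge0$, and none if $\mu<0$. Sum these bounds over the semistable bundles $\Sym^jN^*\otimes D$.
\end{proof}

\begin{lemma}\label{L:integrate}
In Lemma \ref{L:h0}, suppose $D\cdot C=1$ and $h^0(\widehat Y,kD)=k^d/d!+o(k^d)$. Let $N\to Q$ be a quotient line bundle of degree $1$, with kernel $N'$. Then there is a smooth formal hypersurface of $\widehat Y$ in which $C$ has normal bundle $N'$.
\end{lemma}
\begin{proof}
We may assume $d\ge3$. Let $I$ be the ideal of $C$. For $w\ge2$ we construct compatible ideals $I_w$ which are locally of the form $(y)+I^w$, where $y$ generates $Q^*\subset I/I^2$. The ideal $I_2$ is given. A splitting of
$$0\to\Sym^wN'^*\to I_w/II_w\to Q^*\to0$$
gives $I_{w+1}$. Suppose this sequence does not split.

Let $P\to C$ be the bundle of lines in $N'$, with tautological subbundle $\Lambda$. The induced extension $0\to\Lambda^{-w}\to\cE\to Q^*\to0$ on $P$ does not split. By the Enriques--Severi lemma it remains nonsplit on a general complete intersection curve $C'$ of high degree, for any polarization. (If $\dim P=1$, take $C'=P$.) Measure slopes on $C'$ after dividing by $\deg(C'/C)$. Since $N'$ is semistable of slope $1$, the class $\Lambda^{-1}\otimes D$ is nef with top self-intersection $0$. Choosing the polarization close to it, we can make the slope of $\Lambda|_{C'}$ exceed $1/2$. Then $\Lambda^{-w}$ has slope less than $-1$. As the extension is nonsplit, $\mu_{\max}(\cE|_{C'})\le-1-\gamma$ for some $\gamma>0$ independent of the general $C'$.

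Filter $\cO_{\widehat Y}$ by giving $I$ weight $1$ and $I_w$ weight $w$. Let $R_m$ be the graded pieces, and write $m=wi+r$ with $0\le r<w$. A nonzero section of $R_m\otimes kD$ induces a nonzero section of $\Lambda^{-r}\otimes\Sym^i\cE\otimes kD$ on $P$, hence on a general $C'$. Therefore $\lfloor m/w\rfloor\le k/(1+\gamma)$.

Each $R_m$ is filtered by the semistable bundles $Q^{-i}\otimes\Sym^jN'^*$ with $wi+j=m$. Summing the bounds used in Lemma \ref{L:h0} over all $(i,j)$ gives $\binom{k+d}d$. We may now omit the terms with $i>k/(1+\gamma)$, which form a positive proportion of the sum. This contradicts the hypothesis.
\end{proof}

\section{\rm The case with $m\ge n+2$ or $L^n\ge2$}

For $L$ ample, let $\Delta_x$ be the Okounkov body of $L$ for the valuation $\nu$ at $x$ (\cite{LM}). Let $\Delta=\{z\in\mathbb R^n_{\ge0}:|z|\le1\}$.

\begin{thm}\label{T:numerical}
Let $L$ be a nef and big divisor on $X$, and let $m\ge n+1$. Suppose $|K_X+mL|$ is not birational. Then $m=n+1$ and $L^n=1$. If $L$ is ample, then $\Delta_x=\Delta$ for every generic $x$.
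\end{thm}
\begin{proof}
Write $L\sim_\bQ A_0+G$ over $\Bbbk$, with $A_0$ ample and $G$ effective. Take $A_0=L$ and $G=0$ if $L$ is ample. Fix a small rational $\epsilon>0$ and a very ample divisor $H=p((1-\epsilon)L+\epsilon A_0)$, with $a:=p(1-\epsilon)\ge1$.

Let $Z$ be a subvariety of dimension $d\ge1$ through a generic point. Then $H^d\cdot Z\ge a^dL^d\cdot Z\ge a^d$. Let $V_Z(k)$ be the image of $H^0(X,kH)$ in $H^0(Z,kH)$, and $h_Z(k)$ its dimension. Project $Z$ finitely to $\bP^d$. The first $H^d\cdot Z$ powers of a general linear form are independent over the function field of $\bP^d$. Hence $d!\,h_Z(l)\ge a^d(l-a^n)^d$ for $l\ge a^n$. So we can fix $l$, and put $q=l+n$, such that
\begin{equation}\label{E:l}
(d!\,h_Z(l))^{1/d}\ge(1-\epsilon)aq\quad\text{for all such }Z.
\end{equation}
Let $k(Z)$ be the least integer $k\ge n/\epsilon$ such that $I_Z\otimes\cO(kH)$ is globally generated, $d!\,h_Z(k)\ge(1-\epsilon)k^dH^d\cdot Z$, and
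\begin{equation}\label{E:k}
\sum_{1\le i\le k/q}h_Z(k-iq)\ge\frac{(1-\epsilon)k}{q(d+1)}\,h_Z(k).
\end{equation}

For $0\ne s\in V_Z(k(Z))$, let $\fb(s)\subset\cO_X$ be the ideal of the zero scheme of $s$ in $Z$. A {\it basis ideal} of $Z$ is a $\bQ$-ideal $\prod_s\fb(s)^{1/(kh_Z(k))}$, where $k=k(Z)$ and $s$ runs over a basis. It has cost $1$. A valuation $v$ filters $V_Z(k)$ by the numbers $v(\fb(s))$. The largest value $S_Z(v)$ of $v$ on a basis ideal is attained by any basis compatible with this filtration. Any two filtrations have a common compatible basis.

\step1{A chain of centres.}
Let $x$ be generic. We define subvarieties $X=Z_0\supsetneq\dots\supsetneq Z_{r+1}=\{x\}$ and rational numbers $\tau_0,\dots,\tau_r\ge0$. Put
$$F_j(v)=A(v)-\sum_{i<j}\tau_iS_{Z_i}(v).$$
Suppose $Z_0,\dots,Z_j$ and $\tau_0,\dots,\tau_{j-1}$ are given, $\dim Z_j>0$, and $F_j\ge0$ on valuations through $x$. Let $\tau_j$ be the largest number such that $\prod_{i\le j}\fb_i^{\tau_i}$ is lc at $x$ for all basis ideals $\fb_i$ of $Z_i$. The bases form a family of finite type, so only finitely many thresholds occur. Thus $\tau_j$ is rational, $F_{j+1}\ge0$ on valuations through $x$, and $F_{j+1}$ vanishes at one whose centre is properly contained in $Z_j$.

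If $F_{j+1}$ vanishes at two valuations through $x$, then common compatible bases make them lc places of a single $\bQ$-ideal. Its minimal lc centre lies in both centres, and is again the centre of a zero of $F_{j+1}$. So there is a smallest such centre. We call it $Z_{j+1}$.

The construction commutes with $\operatorname{Aut}(\bC/\Bbbk)$. Hence $r$, $\tau_j$ and $d_j=\dim Z_j$ do not depend on the generic point $x$. Moreover
\begin{equation}\label{E:same}
z\in Z_j(x)\text{ generic}\ \Longrightarrow\ Z_i(z)=Z_i(x)\text{ for all }i\le j.
\end{equation}
Indeed, by induction $F_j$ is the same function for $x$ and for $z$. So $Z_j(z)\subset Z_j(x)$ by minimality, and the dimensions agree.

\step2{A good valuation.}
For $1\le j\le r$ there is a valuation $v$ with centre $Z_j$ and $F_j(v)=0$ such that, for $1\le i\le j$,
\begin{equation}\label{E:good}
v(s)<v(I_{Z_i})\quad\text{if }s\in H^0(X,k(Z_i)H)\text{ and }s|_{Z_i}\ne0.
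\end{equation}
The condition for $i=j$ is automatic. Suppose $v$ is given for $j$. Then $F_{j+1}(v)=0$. So $v$ is an lc place of some $\prod_{i\le j}\fb_i^{\tau_i}$ which has $Z_{j+1}$ as an lc centre. Take $v_\delta$ from Lemma \ref{L:approx}. The finite dimensional spaces $\{s:v_\delta(s)\ge v(I_{Z_i})\}$ decrease as $\delta\to0$, and so they stabilize. Thus \eqref{E:good} holds for $v_\delta$ when $\delta$ is small.

\step3{An estimate on each centre.}
We show that, for $0\le j\le r$,
\begin{equation}\label{E:U}
U_j:=\sum_{i\le j}\frac{\tau_i}{d_i+1}\le\frac1{(1-3\epsilon)a}.
\end{equation}
Put $Z=Z_j$ and $d=d_j$. Write the valuation of Step 2 as $v=\ord_E$, with $E$ on a smooth model of $X$. Choose a very general point of $E$. Its image $z\in Z$ is generic. Choose $s_0,\dots,s_d\in H^0(X,H)$ such that $s_0(z)\neq0$ and the $t_\alpha=s_\alpha/s_0$ are coordinates on $Z$ at $z$. Complete their pullbacks to coordinates $(e,t,u)$ on the model, with $E=\{e=0\}$. (For $j=0$, take $E=X$, let $v$ be trivial and omit $e$.)

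Trivialize $H$ by $s_0$. Order monomials by the exponent of $e$, then by the degree in $t$, and then lexicographically. Write the least exponent of a section $s$ as $(\gamma(s),\beta(s))$, where $\gamma(s)\in\bN^d$ is the exponent of $t$. A section which does not vanish on $Z$ has $\beta=0$. Such sections of $lH$ give a set $B$ of $h_Z(l)$ exponents. Products of the $s_\alpha$ give all of $\{0,1\}^d$ in degree $n$.

Fix $i\le j$, and put $k=k(Z_i)$. For $b\le k$, let $\Gamma_b$ be the set of exponents of sections of $bH$ which do not vanish on $Z_i$. By \eqref{E:good}, the exponent depends only on $s|_{Z_i}$. So $\#\Gamma_b=h_{Z_i}(b)$. Lemma \ref{L:count}(ii), \eqref{E:l} and \eqref{E:k} show that the mean of $|\gamma|/k$ over $\Gamma_k$ is at least
$$\frac{(1-\epsilon)^2ad}{d_i+1}-\frac d{2k}\ge\frac{(1-3\epsilon)ad}{d_i+1}.$$
Let $\fb_i$ be the basis ideal of a basis with distinct exponents. This basis is compatible with $v$. So $\fa=\prod_{i\le j}\fb_i^{\tau_i}$ satisfies $v(\fa)=A(v)$.

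Let $v'$ be the monomial valuation with weight $1$ on $e$ and a small rational weight $\delta$ on each $t_\alpha$. Its centre is $z$, and $A(v')=A(v)+d\delta$. By \eqref{E:good}, each basis element has $v'(\fb(s))=v(s)+\delta|\gamma(s)|$. Therefore $v'(\fa)\ge A(v)+\delta(1-3\epsilon)adU_j$. But $\fa$ is lc at $z$ by \eqref{E:same}. This proves \eqref{E:U}.

\step4{The separation.}
Put $T=\sum\tau_i$. We claim that $pT\ge m$. Choose generic points $x\ne y$ such that $K_X+mL$ does not separate $x$ from $y$. Let $j$ be maximal with $Z_j(x)=Z_j(y)$, and put $Z'=Z_{j+1}(y)$. By \eqref{E:same}, $x\notin Z'$ and the function $F_{j+1}$ is common to $x$ and $y$. Take a zero $v'$ of $F_{j+1}$ with centre $Z'$. For the chain of $x$, take a zero $v$ of $F_{r+1}$ with centre $x$.

Bases compatible with both valuations give a $\bQ$-ideal $\fa$ of cost $T$, lc at $x$, with $v(\fa)=A(v)$ and $v'(\fa)\ge A(v')$. If $pT<m$, then Lemma \ref{L:nadel} applies to $\fa^{1-\delta'}(\fm_xI_{Z'})^\delta$ for $0<\delta'\ll\delta\ll1$. This is a contradiction.

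\step5{The conclusion.}
We have
$$T=\sum_{j<r}(d_j-d_{j+1})U_j+(d_r+1)U_r.$$
The coefficients are positive integers with sum $n+1$. By \eqref{E:U}, $m\le pT\le pU_0+n+O(\epsilon)$. Hence $m=n+1$ and $p\tau_0\ge n+1-O(\epsilon)$. Since $\tau_0S_X(\ord_x)\le n$, we get
$$S_X(\ord_x)/p\le\frac n{n+1}+O(\epsilon).$$
By Lemma \ref{L:count}(i), the left side is at least $\frac n{n+1}(L^n)^{1/n}-O(\epsilon)$. Thus $L^n=1$. If $L$ is ample, the left side tends to the mean of $|z|$ over $\Delta_x$ as $\epsilon\to0$. Among convex bodies of volume $1/n!$ in the orthant, only $\Delta$ has mean at most $n/(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:can}(1)]
Let $L$ be the pullback of $K_X$ to a resolution $X'$. Then $H^0(X',K_{X'}+(m-1)L)=H^0(X,mK_X)$. By Theorem \ref{T:numerical}, $\phi_m$ is birational for $m\ge n+3$, and for $m=n+2$ if $K_X^n\ge2$. By Riemann--Roch, $(K_{X'}+(n-1)L)\cdot L^{n-1}=nK_X^n$ is even. So $K_X^n\ge2$ when $n$ is odd.

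For $n$ even, the Fermat hypersurface $X_{2n+6}\subset\bP(1^n,2,n+3)$ is smooth with canonical sheaf $\cO(1)$. Forms of degree $n+2$ do not involve the last variable, so $\phi_{n+2}$ is not birational. For $n$ odd, take the product of the example of dimension $n-1$ with a curve of genus $2$. Its map $\phi_{n+1}$ is not birational.
\end{proof}

\section{\rm The case with $m=n+1$ and $L^n=1$}

From now on $L$ is ample, $n\ge2$, and $M:=K_X+(n+1)L$ does not define a birational map. Put $c=n-1$. Costs are taken with respect to $L$.

\begin{thm}\label{T:curve}
Let $x\ne y$ be generic points such that $M$ does not separate $x$ from $y$. Then $x$ and $y$ lie on a balanced curve $C$ with $L\cdot C=1$, and $H^0(X,M)\to H^0(C,M|_C)$ is surjective.
\end{thm}
\begin{proof}
Let $E_x$ and $E_y$ be the exceptional divisors over $x$ and $y$. By Theorem \ref{T:numerical}, $\vol(L-sE_x)=1-s^n$ for $0\le s\le1$. The Seshadri constant is the largest $s_0$ such that $\vol(L-sE_x)=L^n-s^n$ on $[0,s_0]$ (\cite{KF}, Theorem 2.3). So $L-E_x$ is nef, and so is $L-E_y$. In particular $\fm_x$ and $\fm_y$ have cost arbitrarily close to $1$.

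Suppose $\fa$ has cost $t$ and is klt on a punctured neighbourhood of $x$. Multiply it by powers of $\fm_x$ and $\fm_y$ to reach order $n$ at both points. Lemma \ref{L:nadel} gives
\begin{equation}\label{E:cost}
t+(n-\ord_x\fa)_++(n-\ord_y\fa)_+\ge n+1.
\end{equation}

\step1{The order of vanishing at $y$.}
Let $G$ be the concave transform of $\ord_y$ on the interior of $\Delta$ (\cite{BC}). Up to boundary, $\{G\ge b\}$ is the Okounkov body of the sections $s$ of $kL$ with $\ord_ys\ge bk$. So it has volume $(1-b^n)/n!$. If $z$ is rational and $G(z)>b$, then some such section has $\nu(s)=kz$. The mean of $G$ is $n/(n+1)$.

Let $\frac1{n+1}<\theta<\frac1n$ be rational, and take such a section for $z=(\theta,\dots,\theta)$. By Lemma \ref{L:initial}, $(s)^{1/(k\theta)}$ is lc at $x$. Apply \eqref{E:cost} to slightly smaller powers. We get $1/\theta+(n-b/\theta)_+\ge n+1$, and hence
$$G(\theta,\dots,\theta)\le1-\theta.$$
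So the value of $G$ at the barycentre is at most its mean. A concave function with this property is affine. The values of $1-G$ at the vertices are nonnegative, with sum $1$ and maximum $1$. Thus $1-G$ is a barycentric coordinate. The displayed inequality excludes $G=|z|$. After renumbering the coordinates,
$$G=1-z_n.$$

If $L-\frac12(E_x+E_y)$ were ample, there would be sections with $\ord_ys>k/2$ and $\nu(s)/k$ an interior point with $z_n>1/2$. This is impossible. The class is nef, so by Nakai's criterion some subvariety $C\subset X$ of dimension $d$ satisfies $L^d\cdot C=2^{-d}(\mult_xC+\mult_yC)$. Each multiplicity is at most $L^d\cdot C$. Hence $d=1$ and
\begin{equation}\label{E:seshadri}
L\cdot C=\mult_xC=\mult_yC.
\end{equation}

\step2{Sections which vanish to high order along a curve.}
Let $\eta>0$ be small. By Step 1 we can choose $s_1,\dots,s_c\in H^0(X,kL)$ such that $\nu(s_i)/k$ is within $\eta$ of the $i$-th unit vector, and $s_i$ has order at least $(1-n\eta)k$ at both $x$ and $y$. Put $\fa=(s_1,\dots,s_c)^{1/k}$ and $\mathfrak p=(z_1,\dots,z_c)$. Fix $j\ge1$. For small $\eta$, Howald's formula and Lemma \ref{L:initial} show that
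\begin{equation}\label{E:lead}
\text{every monomial of }\mathfrak p^j\text{ leads an element of }\cJ(\fa^{j+c-1/2}).
\end{equation}
By \eqref{E:cost}, $\fa^{c+3n^2\eta}$ is not klt along some curve $C_\eta$ through $x$. By \eqref{E:lead} with $j=1$, this curve is smooth at $x$, and the leading monomials of its ideal $I$ are those of $\mathfrak p$.

We claim that $\ord_{C_\eta}\fa\to1$ as $\eta\to0$. Fix an integer $R\geq1$. Restrict $\fb=(s_1,\dots,s_c)+I^{Rk}$ to a general slice transversal to $C_\eta$. Let $1=e_0,e_1,\dots,e_c$ be its mixed multiplicities there, so that $e_1$ is its order and $e_c$ its multiplicity. The inequality of Demailly and Pham \cite{DP}, together with subadditivity of thresholds for sums of ideals, gives
$$\sum_{i=1}^c\frac{ke_{i-1}}{e_i}\le k\lct(\fb)\le c+3n^2\eta+\frac cR.$$
The colength of $\fb^l$ on the slice is the multiplicity of the one-dimensional ring $\cO_{X,x}/\fb^l$. It does not change when $\fb^l$ is replaced by its ideal of leading monomials. So $e_c$ is at most the multiplicity of the ideal generated by $\mathfrak p^{Rk}$ and the $z^{\nu(s_i)}$, with $z_n$ set equal to $1$. This gives $e_c\le(1+o(1))k^c$ as $\eta\to0$. The $c$ numbers $ke_{i-1}/e_i$ therefore have product at least $1-o(1)$. Let $\eta\to0$ and then $R\to\infty$. By the equality case of the inequality of means, all these numbers tend to $1$. The claim follows.

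\step3{Generation along $C$.}
Fix $j$, take $\eta$ small, and put $J=\cJ(\fa^{j+c-1/2})$. By Step 2, $J\subset I^{(j)}$ and $J\subset\fm_y^{j-1}$. By \eqref{E:lead}, $J=I^j$ near $x$. By Nadel vanishing and regularity, $J\otimes\cO(jL+A_1)$ is globally generated, for a divisor $A_1$ independent of $j$ and $\eta$. For large $j$, \eqref{E:seshadri} forces all its sections to vanish on $C$. So $C_\eta=C$. Thus $C$ is smooth at $x$, $L\cdot C=1$, and
\begin{equation}\label{E:gen}
I_C^{(j)}\otimes\cO(jL+A_1)\text{ is generated by sections at }x\text{ for all }j\gg0.
\end{equation}

\step4{The curve $C$ is smooth.}
Spread out $C$ over $\Bbbk$. We get a smooth family of projective curves $\cC\to B$ and a morphism $e:\cC\to X$. Here $B$ is smooth and generically finite over its image in the Chow variety, and the fibre over a generic point $b$ is the normalization $\widetilde C$ of $C$. We will freely shrink $B$ or replace it by an \'etale cover. Since $x$ is generic, $e$ is dominant. So $\dim B\ge c$.

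A vector $0\ne\xi\in T_bB$ gives a nonzero normal vector field along $\widetilde C$. If $s$ vanishes to order $j$ along $C$, let $\xi^js$ be the value of its $j$-th Taylor form on this field. By \eqref{E:gen}, some $\xi^js$ is a nonzero section of a line bundle of degree $j+O(1)$ on $\widetilde C$. Suppose $C$ has a singular point $o$. We will find $\xi\neq0$ such that every $\xi^js$ has at least $3j/2$ zeros, which is a contradiction.

The point $o$ moves with $b$, and the multiplicities of its branches are constant. Let $\rho:T_bB\to T_oX$ be the differential of this motion.

Suppose first that there are two smooth branches at $o$. Their union is a complete intersection in a smooth surface germ. So $s$ lies in the $j$-th power of its ideal $I'$. As $\dim B\ge n-1$, we can choose $\xi\ne0$ with $\rho(\xi)$ tangent to this surface. For $f\in I'$, the derivative $\xi f$ vanishes at $o$ on each branch. So $\xi^js$ has at least $2j$ zeros.

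Otherwise there is a singular branch $\gamma(t)$. Along it the field is $\xi(t)=\rho(\xi)+O(t^2)$. If $\rho$ has a kernel, we are done. If not, choose coordinates $(u,u')$ such that $\{du=0\}$ lies in the image of $\rho$, and $u$ is not constant on the branch. After subtracting a function of $u$ from $u'$, we can write
$$\gamma(t)=(t^m,\ t^rw+t^{r+1}w_1+\cdots),\qquad m,r\ge2,\quad m\nmid r,\quad w\ne0.$$
Choose $\xi$ with $\rho(\xi)=w$. For a primitive $m$-th root of unity $\zeta$, we have $\gamma(\zeta t)-\gamma(t)=(\zeta^r-1)t^rw_\zeta(t)$, where
$$w_\zeta(t)=w+c_\zeta tw_1+O(t^2),\qquad c_\zeta=\frac{\zeta^{r+1}-1}{\zeta^r-1}.$$
Let $P_t$ be the $j$-th Taylor form of $s$ at $\gamma(t)$. An $i$-th derivative of $s$, evaluated at $\gamma(t)+\lambda w_\zeta(t)$, is divisible by $\lambda^{j-i}(\lambda-(\zeta^r-1)t^r)^{j-i}$. Its coefficient of $\lambda^{j-i}$ is therefore divisible by $t^{2(j-i)}$. It follows that $P_t(w_\zeta(t)+O(t^2))$ is always divisible by $t^{2j}$.

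If $c_\zeta=0$, we are done. Otherwise $c_{\zeta^{-1}}=\zeta^{-1}c_\zeta\ne c_\zeta$. Let $\mu$ be the order at the origin of $Q(t,z)=P_t(\xi(t)+zw_1)$. The lowest form of $Q$ has degree at most $j$ in $z$. Let $\mu_\pm$ be its multiplicities along the lines $z=c_{\zeta^{\pm1}}t$, so that $\mu_++\mu_-\le j$. Substituting $z=c_{\zeta^{\pm1}}t+z't^2$, with $z'$ general, gives $\mu+\mu_\pm\ge2j$. Hence $\mu\ge3j/2$. Since $\xi^js=Q(t,0)$, this is the required bound.

\step5{The curve $C$ is balanced.}
Let $N$ be its normal bundle. By \eqref{E:gen}, $\Sym^jN^*\otimes\cO(jL+A_1)$ is generically generated for large $j$. So every subbundle of $N$ has slope at most $1$.

Let $E$ be the exceptional divisor of the blow-up $\widetilde X$ of $C$, and let $0<s<1$. A section which vanishes to order $j$ along $C$ has its leading monomial in $\mathfrak p^j$. So the Okounkov body of $L-sE$ lies in $\{z\in\Delta:z_1+\dots+z_c\ge s\}$. Multiply arbitrary sections by monomials in the $s_i$ of Step 2, and let $\eta\to0$. This shows that the two bodies are equal. Thus
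$$\vol(L-sE)=1-ns^{n-1}+(n-1)s^n.$$
For small $s$ the class is ample, and $(L-sE)^n=1-ns^{n-1}+s^n\deg N$. Hence $\deg N=n-1$, and $C$ is balanced.

\step6{The restriction map.}
For $0<s<1$, the class $(L-sE)|_E$ is ample, and $\vol(L-sE)=(L-sE)^n$. The restricted volume on $E$ is $-\frac1n\frac d{ds}\vol(L-sE)$ by \cite{BFJ}. So the restricted series of $nL-cE$ on $E$ has the same volume as the complete series.

Its asymptotic multiplier ideal is therefore trivial. Otherwise, by subadditivity, its members of degree $k$ would vanish to order $k$ at a fixed point, and the volume would drop. So there is an effective $\widetilde D\sim_\bQ nL-cE$, not containing $E$, with $(E,\widetilde D|_E)$ klt. By inversion of adjunction, $(\widetilde X,E+\widetilde D)$ is plt near $E$. The image $D\sim_\bQ nL$ of $\widetilde D+cE$ then satisfies $\cJ(D)=I_C$ near $C$. Nadel vanishing gives the surjectivity.
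\end{proof}

\section{\rm The exceptional manifolds}

We keep the notation of Section 3, including the family $\cC\to B$ and the map $e$. Let $g$ be the genus of $C$. We have
$$M|_C=K_C+D_0,\qquad D_0=(n+1)L|_C-\det N,\qquad\deg D_0=2.$$
There are two types: (I) $g\le1$, and (II) $g\ge2$.

\begin{claim}\label{C:low}
If $C$ is of type (I), then $(X,L)$ is as in (a), (b), or (c) with $g=1$.
\end{claim}
\begin{proof}
By Lemma \ref{L:h0}, no nonconstant morphism from $X$ to a projective variety contracts $C$. We have $(K_X+(n-1)L)\cdot C=2g-2\le0$. If $K_X+(n-1)L$ is nef, it is semiample, and so it is numerically trivial. Then $(X,L)$ is a del Pezzo manifold of degree $1$, that is, $X_6\subset\bP(1^n,2,3)$ (\cite{Fu}, \S8).

If $K_X+(n-1)L$ is not nef, then $(X,L)$ is $(\bP^n,\cO(1))$, $(\bP^2,\cO(2))$, a quadric, or a scroll $\bP(\cE)$ over a curve (\cite{Fu}, \S11). The second and third cases have $L^n>1$. In the last case $\cE$ is ample of rank $n$ and degree $1$, and $C$ dominates the base. So the base is elliptic and $\cE$ is stable.
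\end{proof}

\begin{claim}\label{C:hyp}
Let $C'\subset X$ be any balanced curve with $L\cdot C'=1$.

(i) Restriction to $C'$ is injective on the group $\Pic^\tau(X)$ of numerically trivial line bundles.

(ii) Let $Q$ be a quotient line bundle of degree $1$ of the normal bundle of $C'$. Then there is a prime divisor $H\supset C'$ with $H\equiv L$ and $\cO_{C'}(H)\cong Q$.
\end{claim}
\begin{proof}
(i) A nontrivial kernel would contain a nontrivial torsion element. Then $C'$ would lift to a connected \'etale cover on which $L$ has volume at least $2$. This contradicts Lemma \ref{L:h0}.

(ii) Lemma \ref{L:integrate} gives a formal hypersurface $\widehat H$. By Lemma \ref{L:h0} for $\widehat H$, its Zariski closure is a prime divisor $H$. The leading term of the equation of $H$ along $C'$ shows that $H\cdot C'\ge\mult_{C'}H\ge1$. Filter $H^0(X,kL)$ by the order of vanishing along $H$. The $i$-th graded piece injects into $H^0(\widehat H,kL-iH)$. By Lemma \ref{L:h0},
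$$1=L^n\le n\int_0^\infty(1-sH\cdot C')_+^{n-1}\,ds.$$
So $H\cdot C'=1$ and equality holds. The leading term then identifies $\cO_{C'}(H)$ with $Q$. For small $s$ the class $L-sH$ is ample, and the equality gives $(L-sH)^{n-1}\cdot H=(1-s)^{n-1}$. Thus $L^{n-1}H=L^{n-2}H^2=1$. By the Hodge index theorem, $H\equiv L$.
\end{proof}

For the remaining claims, $C$ is of type (II). Note that every effective divisor numerically equivalent to $L$ is prime, because it has degree $1$.

\begin{claim}\label{C:normal}
We have $\dim B=h^0(N)=c$. Let $\Theta$ be the divisor of the determinant of $H^0(N)\otimes\cO_C\to N$. Then $N$ is an iterated extension of the bundles $\cO_C(p)$ with $p\in\Theta$, and each of them is a quotient of $N$. The curve $C$ is hyperelliptic and $D_0$ is its $g^1_2$.
\end{claim}
\begin{proof}
Since $e$ is dominant, $N$ has $c$ generically independent sections. At any zero $p$ of their determinant, some linear combination vanishes. By semistability it generates a subbundle $\cO_C(p)$. The quotient has the same form, with $p$ removed once from the determinant. We can continue in any order. This gives the statements on $N$, and $h^0(N)=c$. As $T_bB$ injects into $H^0(N)$, we get $\dim B=c$.

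By Theorem \ref{T:curve}, $K_C+D_0$ does not separate $x$ from $y$. So $D_0\sim x+y$. If $h^0(D_0)=1$, then $x$ is algebraic over $\Bbbk(b)$. This is impossible, because $\dim B<n$.
\end{proof}

Thus $e$ is generically finite, and $\Phi_M|_C$ factors through the hyperelliptic involution $\iota$. Fix $p\in\Theta$. By Claim \ref{C:hyp}, after a base change we have a family of divisors $H_b\supset C_b$ with $H_b\equiv L$ and $H_b|_{C_b}\sim p(b)$.

\begin{claim}\label{C:const}
The class of $H_b$ in $\Pic(X)$ does not depend on $b$.
\end{claim}
\begin{proof}
Suppose the closure $T$ of the set of these classes has positive dimension. A general curve of the family is not contained in a given $H_b$. So restriction maps $T$ into the Abel curve $C\subset\Pic^1(C)$. By Claim \ref{C:hyp}(i), this gives an isomorphism $\rho_C:T\to C$. In particular $T$ is hyperelliptic, and $\rho_C$ commutes with the involutions $\iota$.

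For $t\in T$, every member of the class $t$ passes through $\rho_C(t)$. If $h^0(t)\ge2$, then $e$ maps the section $b\mapsto\rho_{C_b}(t)$ into the base locus of $t$, which has codimension at least $2$. But $e$ contracts only finitely many divisors. So a generic class $t$ has a unique member $H^t$. For the same reason, $H^t$ is swept out both by the points $\rho_{C_b}(t)$ and by the curves $C_b$ with $[H_b]=t$.

Take $t_2$ generic, and take $x_0\in H^{t_2}$ generic over $\Bbbk(t_2)$. There are two curves $C_1$ and $C_2$ of the family through $x_0$ such that $C_1\subset H^{t_2}$ and $C_2\cap H^{t_2}=\{x_0\}$. Both give generic points of $\cC$. Write $x_0=\rho_{C_1}(t_1)$. Then $t_1$ is generic over the field of definition of $C_1$ and $t_2$. So $t_2\ne t_1,\iota t_1$, and $C_1\not\subset H^{\iota t_1}$. Put
$$x_1=\rho_{C_1}(\iota t_1),\qquad x_2=\rho_{C_2}(\iota t_2).$$
These are generic points of $X$, and both have the same image as $x_0$ under $\Phi_M$.

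The point $x_1$ lies on both $H^{t_2}$ and $H^{\iota t_1}$. The point $x_2$ lies on neither. This is clear for $H^{t_2}$. As for $H^{\iota t_1}$, it meets $C_1$ only at $x_1$, so it misses $x_0$. Hence it meets $C_2$ only at $\rho_{C_2}(\iota t_1)\ne x_2$.

By Theorem \ref{T:curve}, $x_1$ and $x_2$ lie on a balanced curve of degree $1$. Both divisors restrict to $\cO(x_1)$ on this curve. Claim \ref{C:hyp}(i) gives $t_2=\iota t_1$, a contradiction.
\end{proof}

Write $H$ for this constant class. The divisors $H_b$ cover a dense subset of $X$, so $h^0(H)\ge2$. Since $H|_C\sim p$, the point $p$ is a base point of $|H|$.

\begin{claim}\label{C:weier}
We have $\Theta=cp$, the point $p$ is a Weierstrass point of $C$, and $H^1(X,\cO_X)=0$.
\end{claim}
\begin{proof}
The base locus of $|H|$ has dimension less than $\dim B$. So there is a curve in $B$ through $b$ along which the point $p(b)\in X$ is constant. Let $\Gamma$ be its smooth projective model. Let $f:S\to\Gamma$ be the normalized closure of the family in $X\times\Gamma$. The fibres $F$ have degree $1$ for the relatively ample divisor $L$, so they are all integral.

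Let $\sigma$ be the section given by $p$. A general member of $|H|$ pulls back to $\sigma$ plus fibres. So $\sigma$ is Cartier, and $L\equiv\sigma+\lambda F$ on $S$ for some $\lambda$. From $L\cdot\sigma=0$ we get $\sigma^2=-\lambda=-L^2\cdot S<0$.

Let $\sigma'$ be any section which is Cartier and satisfies $\sigma'\equiv\sigma+\mu F$. The surface $S$ is smooth along both sections. Adjunction gives
$$0=(K_S+\sigma')\sigma'-(K_S+\sigma)\sigma=2g\mu.$$
Hence $\sigma\cdot\sigma'=\sigma^2<0$, and so $\sigma'=\sigma$.

Claim \ref{C:const} holds for every point of $\Theta$, so each of these points gives such a section. Therefore $\Theta=cp$. It follows that $(n+1)L-nH$ restricts to $\iota p$ on a general fibre. So $\iota p$ also gives such a section, and $\iota p=p$.

By semicontinuity, on every fibre the Weierstrass semigroup at $\sigma$ contains $2$. It has $g$ gaps, so it is $\langle2,2g+1\rangle$. Therefore $R^1f_*\cO_S$ is an iterated extension of the negative line bundles $\cO_\sigma(j\sigma)$, where $j$ runs over the gaps. It has no sections. So $H^1(X,\cO_X)\to H^1(C,\cO_C)$ is zero. This map is injective by Claim \ref{C:hyp}(i).
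\end{proof}

\begin{claim}\label{C:sections}
We have $h^0(X,H)=n$, and the base scheme of $|H|$ is the reduced point $p$.
\end{claim}
\begin{proof}
The sections of $H$ which vanish on $C$ are those which vanish at $x$. Let $u_1,\dots,u_k$ be a basis of them, and complete it by $u_0$ to a basis of $H^0(X,H)$. Put $Y_i=\{u_1=\dots=u_i=0\}$.

We show by induction, for $i\le\min(k,c)$, that $Y_i$ is integral of codimension $i$ and degree $1$. Suppose this holds for $i$. By the Koszul complex, Kodaira vanishing and $H^1(\cO_X)=0$,
\begin{equation}\label{E:koszul}
H^0(Y_i,H)=H^0(X,H)/\langle u_1,\dots,u_i\rangle.
\end{equation}
So the next section does not vanish on $Y_i$. Its zero scheme is Cohen--Macaulay of degree $1$, hence integral. If $k\ge c$, then $Y_c=C$, so $k=c$ and the claim follows.

Suppose $k<c$. Then $Y=Y_k$ has dimension $d\ge2$. Away from $\{u_0=0\}$ it is the fibre of $\Phi_H$ through a generic point, so it is smooth there. The divisor $Y\cap\{u_0=0\}$ is integral. Hence $Y$ is normal. The map $N\to\cO_C(p)^{\oplus k}$ given by the $u_i$ is generically surjective. Both bundles are semistable of slope $1$, so it is surjective. Thus $Y$ is smooth along $C$, and $C$ is balanced in $Y$. All Jordan--H\"older factors of $N_{C/Y}$ are $\cO_C(p)$. So there is a nonzero map $\psi:N_{C/Y}\to H|_C$.

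Consider $C$ inside the zero section of the total space of $H|_Y$. Its normal bundle there is $N_{C/Y}\oplus H|_C$. The pullback of $lH$ has $\sum_{i\le l}h^0(Y,iH)\sim l^{d+1}/(d+1)!$ sections. Apply Lemma \ref{L:integrate} to the graph of $\psi$. We obtain a nonzero section $s$ of $H$ on the completion $\widehat Y$ of $Y$ along $C$, and $s$ vanishes on $C$.

This section is regular on $Y$. To see this, consider
$$\sum_{i\ge0}s^iH^0(Y,(l-i)H)\subset H^0(\widehat Y,lH).$$
If $s$ is not a rational section, then the terms $i=0$ and $i=1$ are independent. If $s$ is rational with a pole along a prime divisor $P$, then comparing pole orders shows that the term $i\ge1$ adds at least $\dim H^0(Y,(l-i)H)|_P$ dimensions. In both cases the sum has dimension at least $2l^d/d!-o(l^d)$. This contradicts Lemma \ref{L:h0}.

So $H^0(Y,H)$ contains a nonzero section which vanishes on $C$. By \eqref{E:koszul} it is spanned by $u_0$, which is a contradiction.
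\end{proof}

\begin{claim}\label{C:ring}
If $C$ is of type (II), then $(X,L)$ is as in (c).
\end{claim}
\begin{proof}
Blow up $p$, and let $E$ be the exceptional divisor. Then $|H|$ gives a flat morphism $f$ onto $\bP^{n-1}$, with integral fibres of arithmetic genus $g$. The divisor $E$ is a section, $\cO_E(E)=\cO(-1)$, and $H$ pulls back to $E+f^*\cO(1)$. As in Claim \ref{C:weier}, the semigroup at $E$ is $\Sigma=\langle2,2g+1\rangle$ on every fibre. So $f_*\cO(jE)$ is an iterated extension of the bundles $\cO(-i)$ with $i\in\Sigma$ and $i\le j$, taken in order of increasing $i$. These extensions split. Thus
$$H^0(X,jH)\cong\bigoplus_{i\in\Sigma,\ i\le j}H^0(\bP^{n-1},\cO(j-i)).$$
The summands with $i=j=2$ and $i=j=2g+1$ give sections $v$ and $w$ which do not vanish at $p$. The monomials in $u_0,\dots,u_c,v,w$ of degree at most $1$ in $w$ form a basis of the section ring. Hence $X$ is a hypersurface of degree $4g+2$ in the smooth locus of $\bP(1^n,2,2g+1)$, and $H=\cO(1)$. Its Picard group is discrete and torsion free (\cite{Mo}, Theorem 3.7). So $L\sim H$.
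\end{proof}

Claims \ref{C:low} and \ref{C:ring} give one direction of Theorem \ref{T:main}. Conversely, in (a) the divisor $M$ is trivial. In (b) we have $h^0(M)=h^0(\cE\otimes\det\cE)=n+1$, and $X$ is not rational. In (c) we have $M=\cO(2g)$, whose sections do not involve the last variable. So $|M|$ is not birational in any of the three cases. This proves Theorem \ref{T:main}.

Finally take $L=K_X$. This is impossible in (a) and (b). In (c) we have $K_X=\cO(2g-1-n)$, so it means $2g=n+2$. This proves Theorem \ref{T:can}(2).

\end{document}
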